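\documentclass[11pt]{article}
\usepackage[textwidth=160mm,textheight=220mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hp}{\hat{\pi}}
\newcommand{\hd}{\hat{d}}

\begin{document}
\title{\textbf{Free groups from pairs of mapping classes\\ in a finite index subgroup}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the mapping class group of an orientable surface of finite type has a finite index subgroup in which any two elements either commute or generate a free group of rank two. In genus zero this is a theorem of Leininger--Margalit. It follows that there is an exponent $N$, depending only on the surface, such that the $N$th powers of any two mapping classes commute or generate a free group. We also show that the Leininger--Margalit conjecture on the Torelli group holds in the Johnson kernel apart from finitely many conjugacy classes of commutators, and without exception in all sufficiently deep terms of the Johnson filtration.
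\end{abstract}

\section{Introduction}
Let $S$ be a connected oriented surface of finite genus with finitely many punctures, and assume that a pants decomposition of $S$ has at least two curves. We write $\Mod(S)$ for the mapping class group, $\Mod(S)[m]$ for the kernel of its action on $H_1(S;\Z/m)$, and $C(S)$ for the curve graph. Commutators are $[f,g]=fgf^{-1}g^{-1}$. An isometry $h$ of a metric space $X$ has stable length
$$\|h\|=\|h\|_X:=\lim_{j\to\infty}\frac{d(x,h^jx)}{j}.$$
This number does not depend on $x\in X$, and it is at most $d(x,hx)$.

We say that a group has the \emph{Baudisch property} if any two of its elements either commute or generate a free group of rank two. Baudisch proved that right--angled Artin groups have this property \cite{Bau}. Torsion and braid relations show that $\Mod(S)$ does not. We will use subsurface projections to show that a finite index subgroup of $\Mod(S)$ does.

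\subsection{Related results and questions}
The following is known about the group generated by two mapping classes.
\begin{itemize}
\item In \cite{Iv} and \cite{McC}, Ivanov and McCarthy showed that high powers of two independent pseudo--Anosov mapping classes generate a free group. In \cite{Fuj}, Fujiwara showed that, for such pairs, the powers can be bounded in terms of $S$.

\item In \cite{Man}, Mangahas showed that every finitely generated subgroup of $\Mod(S)$ which is not virtually abelian contains a free group of rank two generated by words whose length is bounded in terms of $S$.

\item In \cite{Kob}, Koberda showed that any $f,g\in\Mod(S)$ have powers which commute or generate a free group. See also Clay--Leininger--Mangahas \cite{CLM} and the effective version by Runnels \cite{Run}. In these results the powers depend on $f$ and $g$.

\item In \cite{LM}, Leininger--Margalit showed that pure braid groups have the Baudisch property. Hence so does a finite index subgroup of $\Mod(S)$ when $S$ has genus zero, and one exponent then works for all pairs $f,g$. They discuss extensions to other surfaces in \cite[\S5]{LM}. They observe that the obvious finite index candidates, the groups $\Mod(S)[m]$, fail. They conjecture that the Torelli group of a closed surface, which has infinite index, has the property \cite[Conjecture 5.1]{LM}. Stukow verified this for certain pairs of bounding pair maps \cite{Stu}.

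\item In \cite{HMS}, Hagen--Martin--Sartori say that a group satisfies the \emph{uniform power alternative} if there is $N\geq1$ such that $f^N$ and $g^N$ always commute or generate a free group of rank two. They prove it for several classes of groups, and ask for conditions under which it holds in hierarchically hyperbolic groups \cite[Question 6.21]{HMS}. Mapping class groups are the motivating examples of such groups.
\end{itemize}

Two questions remain for a general surface. Does $\Mod(S)$ satisfy the uniform power alternative? More strongly, does it have a finite index subgroup with the Baudisch property? To our knowledge, both were open for every surface of genus at least three.

\subsection{Results}
We answer both questions affirmatively. The precise statement uses the following class of subgroups.

\begin{definition}\label{admissible}
A finite index subgroup $G\leq\Mod(S)$ is \emph{admissible} if
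\begin{itemize}
\item $G\leq\Mod(S)[3]$, and
\item for every $h\in G$ and every curve $c$, either $h(c)=c$ or $i(c,h(c))>0$.
\end{itemize}
\end{definition}

Admissible subgroups exist for every $S$: intersect $\Mod(S)[3]$ with the color preserving subgroup of Bestvina--Bromberg--Fujiwara \cite[Proposition 5.8]{BBF}.

\begin{theorem}\label{main}
Let $G\leq\Mod(S)$ be admissible.
\begin{enumerate}
\item There is a union $\mathcal F$ of finitely many conjugacy classes of $\Mod(S)$ such that any $f,g\in G$ with $[f,g]\notin\mathcal F$ freely generate a free group of rank two.
\item There is a finite index normal subgroup $\Gamma$ of $\Mod(S)$, contained in $G$, such that any $f\in G$ and $g\in\Gamma$ either commute or freely generate a free group of rank two. In particular, $\Gamma$ has the Baudisch property.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) is in the spirit of Delzant's theorem that a torsion--free hyperbolic group has finitely many conjugacy classes of non--free two--generator subgroups \cite{Del}.

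The second condition of Definition \ref{admissible} cannot be dropped. On a closed surface of genus at least three, some $g$ in the Torelli group sends a curve $c$ to a disjoint curve $c'\neq c$. Let $f=t_c^{3j}$ with $j\geq 1$, where $t_c$ is the Dehn twist along $c$. Then $\langle f,g\rangle\leq\Mod(S)[3]$ contains $\Z^2$, and the commutators $[f,g]=t_c^{3j}t_{c'}^{-3j}$ are pairwise non--conjugate.

A finite index subgroup with the Baudisch property also exists for the orientable finite type surfaces that we excluded. Without boundary, their mapping class groups are finite or virtually free. The mapping class group of a surface with boundary embeds in that of a larger surface without boundary \cite[Theorem 3.18]{FM}.
\end{remark}

The theorem has the following consequences.

\begin{corollary}\label{power}
There exists $N=N(S)\geq1$ such that, for all $f,g\in\Mod(S)$ and all multiples $p,q$ of $N$, the elements $f^p$ and $g^q$ either commute or generate a free group of rank two.
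\end{corollary}

For closed $S$, let $\pi=\pi_1(S)$ and let $\gamma_1\pi=\pi,\gamma_2\pi,\dots$ be its lower central series. Let $\mathcal I_k(S)$ be the kernel of $\Mod(S)\to\Out(\pi/\gamma_{k+1}\pi)$. Thus $\mathcal I_1(S)$ is the Torelli group and $\mathcal I_2(S)$ is the Johnson kernel.

\begin{corollary}\label{johnson}
Let $S$ be closed.
\begin{enumerate}
\item If $f,g\in\mathcal I_2(S)$ do not generate a free group of rank two, then $[f,g]$ lies in one of finitely many conjugacy classes of $\Mod(S)$.
\item For all sufficiently large $k$, the group $\mathcal I_k(S)$ has the Baudisch property.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem \ref{main} also gives \cite[Conjecture 5.1]{LM} for a finite index subgroup of the Torelli group. We do not prove the conjecture for the whole Torelli group, and we do not estimate the index of $\Gamma$.
\end{remark}

\subsection{Plan of the paper}
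In \S\ref{background} we explain what limits the earlier approaches and state the results that we quote. In \S\ref{warmup} we prove a freeness criterion for isometries of a hyperbolic space (Proposition \ref{criterion}). It applies when an element cannot move a point far if one of its nonzero powers almost fixes that point. We also verify this hypothesis for curve graphs. In \S\ref{maintheorem} we verify it for quasi--trees of curve graphs (Proposition \ref{roots}), show that these spaces detect all but finitely many conjugacy classes (Lemma \ref{finite}), and deduce the results above.

\section{Background}\label{background}

\subsection{Leininger--Margalit's approach}
A two--generator group which maps onto a free group of rank two is itself free. Pure braid groups have many quotients, obtained by forgetting strands, and the proof in \cite{LM} combines these with $3$--manifold topology and actions on trees. A closed surface has no such forgetful maps.

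\subsection{The approach by high powers}
The results on powers use ping--pong. In terms of subsurface projections, a power of a pure mapping class must move far enough in some curve graph to dominate the projections that are already present. Watanabe \cite{Wat} makes this quantitative for a product $f\phi^j$, where $\phi$ is pure and fixes a curve $a$. He treats all pure classes alike, through a subsurface $Y$ in whose curve graph $\phi$ translates at a uniform rate. He then propagates one large projection along the whole orbit with Behrstock's inequality, and obtains a lower bound for the stable length.

The required power involves $d_Y(f^{-1}(a),f(a))$ \cite[Lemma 3.7]{Wat}. Terms of this kind cannot be bounded in terms of $S$, and they are the obstacle to a uniform exponent.

\subsection{Our approach}
We use Watanabe's mechanism in the opposite direction: we assume that some power $h^n$ almost fixes a point, and we deduce a bound for $h$ which does not depend on $n$. The uniform rate enters in Lemma \ref{curvegraph}, and the propagation enters in Lemma \ref{propagate}. Once we have this bound, Nielsen moves remove the cancellation that obstructs ping--pong. These moves do not change the stable length of the commutator.

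\subsubsection{Subsurface projections}
A \emph{subsurface} is an isotopy class of connected essential subsurfaces other than a pair of pants. We allow $S$ itself and non--peripheral annuli. We use the curve graphs $C(Y)$ and the projections $\pi_Y$ of \cite[\S2]{MM2}, and we write $d_Y(a,b)=\diam(\pi_Y(a)\cup\pi_Y(b))$. There are finitely many $\Mod(S)$--orbits of subsurfaces, and the graphs $C(Y)$ are uniformly hyperbolic \cite{MM1,MM2}.

If $Y$ is an annulus, the vertices of $C(Y)$ are arcs in the compactified annular cover. Their algebraic intersection number is invariant under the stabilizer of $Y$. By \cite[\S2.4]{MM2}, it satisfies
\begin{equation}\label{annulus}
d_Y(p,q)=1+|p\cdot q|\quad(p\neq q),\qquad |p\cdot q+q\cdot r-p\cdot r|\leq1.
\end{equation}

\subsubsection{Pure mapping classes}
Let $h\in\Mod(S)[3]$, and let $\sigma(h)$ be its canonical reduction system. We use the following results of Ivanov \cite{Iv}.
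\begin{itemize}
\item If $h$ preserves a multicurve, then it preserves each of its curves with orientation, and each complementary component. It also fixes every puncture.
\item On each component of $S\setminus\sigma(h)$, the class $h$ is the identity or pseudo--Anosov.
\item A curve fixed by a nonzero power of $h$ is fixed by $h$. Hence the same holds for subsurfaces.
\end{itemize}

We call $Z$ an \emph{active domain} of $h$ if it is a pseudo--Anosov component, or an annulus around a curve of $\sigma(h)$ which borders no pseudo--Anosov component. In the second case $h$ acts near $Z$ as the $j$th power of a Dehn twist for some $j\neq0$, and $\|h\|_{C(Z)}=|j|$. Together with \cite[Proposition 3.6]{MM1}, this gives the next lemma; compare \cite[Corollary 2.7]{Wat}.

\begin{lemma}\label{rate}
There exists $k(S)>0$ such that $\|h\|_{C(Z)}\geq k(S)$ for every $h\in\Mod(S)[3]$ and every active domain $Z$ of $h$. In particular, $d_Z(p,h^jp)\geq k(S)|j|$ whenever $\pi_Z(p)\neq\emptyset$.
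\end{lemma}

\subsubsection{Four key tools}
The first two tools are due to Masur--Minsky \cite[Theorems 3.1, 6.12 and 7.1]{MM2}. We fix a word length $|\cdot|$ on $\Mod(S)$ and a complete marking $\mu$ of $S$.

\begin{theorem}[Bounded geodesic image theorem]\label{BGIT}
There exists $M=M(S)$ such that, if $Z\subsetneq Y$ and every vertex of a geodesic from $p$ to $q$ in $C(Y)$ projects nontrivially to $Z$, then $d_Z(p,q)\leq M$.
\end{theorem}

\begin{theorem}[Distance formula]\label{DF}
For every sufficiently large $T$, the word length $|h|$ agrees, up to multiplicative and additive constants independent of $h$, with the sum of those $d_Y(\mu,h\mu)$ which are at least $T$.
\end{theorem}

Let $G$ be admissible, and let $\Y$ be a $G$--orbit of subsurfaces. If $h\in G$ and $\partial Y$ is disjoint from $h(\partial Y)$, then $h$ fixes each curve of $\partial Y$, so $hY=Y$. Hence distinct members of $\Y$ have intersecting boundaries. For such a family, subsurface projections satisfy Behrstock's inequality \cite{Beh} and the other projection axioms of \cite{BBF}; see \cite[\S5]{BBF}.

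The third tool is the resulting quasi--tree of curve graphs. We need the sharpened version of Bestvina--Bromberg--Fujiwara--Sisto \cite{BBFS}, in which Behrstock's inequality becomes an equality. Items (1) and (2) below are Theorem 4.1 of that paper and its proof. Item (3) is Proposition 2.3, item (4) is Lemma 3.6, and item (5) is in \S6.

\begin{theorem}[\cite{BBF,BBFS}]\label{QT}
There are constants $K>\theta>0$ and $A\geq1$, and nonempty sets of vertices $\hp_Y(U)\subseteq C(Y)$, defined $G$--equivariantly for distinct $Y,U\in\Y$, with the following properties. Write $\hd_Y(U,W)=\diam(\hp_Y(U)\cup\hp_Y(W))$.
\begin{enumerate}
\item The set $\hp_Y(U)$ has diameter at most $\theta$ and lies in the $\theta$--neighborhood of $\pi_Y(\partial U)$.
\item If $\hd_Y(U,W)>\theta$, then $\hp_W(U)=\hp_W(Y)$.
\item The set $I(U,W):=\{U,W\}\cup\{Y\neq U,W\mid\hd_Y(U,W)>K\}$ is finite. It has a total order, with least element $U$ and greatest element $W$, such that $\hd_{Y_1}(Y_0,Y_2)>K$ whenever $Y_0<Y_1<Y_2$.
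\item For any $U,V,W\in\Y$, all but at most two elements of $I(U,W)$ lie in $I(U,V)\cup I(V,W)$.
\item There is a connected hyperbolic metric graph $X(\Y)$, obtained $G$--equivariantly from $\bigsqcup_{Y\in\Y}C(Y)$ by adding edges of length $K$, such that for all vertices $x,z$,
$$A^{-1}\Sigma(x,z)\leq d(x,z)\leq A\,\Sigma(x,z)+A,\qquad\text{where}\quad \Sigma(x,z):=\sum_{Y:\ \hd_Y(x,z)>K}\hd_Y(x,z).$$
Here, for $x\in C(V)$, we put $\hp_V(x)=\{x\}$ and $\hp_Y(x)=\hp_Y(V)$ for $Y\neq V$.
\end{enumerate}
\end{theorem}

When $\Y=\{S\}$, the space $X(\Y)$ is $C(S)$.

We call an isometry \emph{$r$--short} if it moves some point by at most $r$. The last tool is the two--generator case of a theorem of Kapovich--Weidmann \cite[Theorem 1]{KW}.

\begin{theorem}[Nielsen reduction]\label{KW}
For every $\delta>0$ there exists $r_1>0$ such that any two isometries of a $\delta$--hyperbolic geodesic space either freely generate a free group, or form a pair which is Nielsen equivalent to a pair whose first element is $r_1$--short.
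\end{theorem}

\section{Construction}

\subsection{Warm--up: a single hyperbolic space}\label{warmup}
Let $X$ be a geodesic space, and write $(y|z)_m=\frac12(d(m,y)+d(m,z)-d(y,z))$. We assume that $X$ is $\delta$--hyperbolic, with $\delta>0$, in the following sense: for $t\leq(y|z)_m$, the points at distance $t$ from $m$ on geodesics $[m,y]$ and $[m,z]$ are at most $\delta$ apart. This implies
\begin{equation}\label{four}
(y|z)_m\geq\min\{(y|w)_m,(w|z)_m\}-\delta.
\end{equation}
We use two standard facts \cite[Chapters 3 and 10]{CDP}. One is the stability of quasi--geodesics. The other is that every isometry $h$ is $(\|h\|+c_\delta)$--short, where $c_\delta$ depends only on $\delta$.

Let $D_h(x):=d(x,hx)$. This function is $2$--Lipschitz, and it is invariant under every isometry which commutes with $h$.

\begin{definition}
An isometric action of a group $G$ on $X$ has \emph{bounded roots} if there is a nondecreasing function $\rho:[0,\infty)\to[0,\infty)$ such that, for all $h\in G$, $x\in X$ and $n\neq0$,
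$$d(x,h^nx)\leq\varepsilon\ \Longrightarrow\ d(x,hx)\leq\rho(\varepsilon).$$
\end{definition}

It is enough to check this for $n\geq1$. If $X$ is a graph with edges of bounded length, it is also enough to check it at the vertices.

\begin{proposition}\label{criterion}
Suppose that $G$ acts on $X$ with bounded roots. There exists $L=L(\delta,\rho)$ such that any $f,g\in G$ with $\|[f,g]\|>L$ freely generate a free group of rank two.
\end{proposition}

For the classical analysis of two isometries of a tree, which is the model here, see \cite{CM} and \cite[\S2]{CS}. We need three lemmas. The first is the usual local--to--global principle.

\begin{lemma}\label{chain}
Let $Q\geq0$ and $x_0,\dots,x_l\in X$ with $l\geq1$. If $d(x_{i-1},x_i)>2Q+2\delta$ for $0<i\leq l$ and $(x_{i-1}|x_{i+1})_{x_i}\leq Q$ for $0<i<l$, then $x_l\neq x_0$.
\end{lemma}
\begin{proof}
We show by induction that $(x_0|x_{i+1})_{x_i}\leq Q+\delta$. This is clear for $i=0$. For $i\geq1$, the inductive hypothesis gives
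$$(x_0|x_{i-1})_{x_i}=d(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}>Q+\delta.$$
By \eqref{four}, $\min\{(x_{i-1}|x_0)_{x_i},(x_0|x_{i+1})_{x_i}\}\leq Q+\delta$, which proves the claim. It follows that $d(x_0,x_{i+1})>d(x_0,x_i)$ for every $i$.
\end{proof}

\begin{lemma}\label{convex}
Let $h$ be $r$--short, and let $w$ lie on a geodesic $[y,z]$. Then
$$D_h(w)\leq\max\{D_h(y)-2d(y,w),\ D_h(z)-2d(z,w),\ 0\}+3r+6\delta.$$
\end{lemma}
\begin{proof}
Choose $p$ with $D_h(p)\leq r$. Since $(z|p)_y+(y|p)_z=d(y,z)$, we may exchange $y$ and $z$ if necessary and assume $d(y,w)\leq(z|p)_y$. The point $v\in[y,p]$ with $d(y,v)=d(y,w)$ is then within $\delta$ of $w$. Put $t=d(p,v)$ and $B=\max\{D_h(y)-2d(y,w),0\}$. We have
$$(v|y)_p=t,\qquad (y|hy)_p\geq d(p,y)-\frac{r+D_h(y)}{2}\geq t-\frac{r+B}{2},\qquad (hy|hv)_p\geq t-r.$$
Applying \eqref{four} twice gives $(v|hv)_p\geq t-r-B/2-2\delta$. Therefore
$$D_h(v)\leq 2t+r-2(v|hv)_p\leq B+3r+4\delta.$$
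Finally, $D_h(w)\leq D_h(v)+2\delta$.
\end{proof}

The next lemma finds a point halfway between the almost fixed sets of two isometries.

\begin{lemma}\label{balanced}
Let $\alpha,\beta$ be $r$--short, and put $Q=Q(r):=6r+14\delta+2$. Suppose that
$$R:=\inf_{x\in X}\max\{D_\alpha(x),D_\beta(x)\}>Q.$$
Then there exists $m\in X$ such that
\begin{enumerate}
\item $D_\alpha(m)$ and $D_\beta(m)$ lie in $[R-Q,R+1]$;
\item $(y|z)_m\leq Q$ whenever $D_\alpha(y)\leq R+1$ and $D_\beta(z)\leq R+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $E=3r+6\delta$, so that $Q=2E+2\delta+2$. Choose $m$ with $D_\alpha(m),D_\beta(m)\leq R+1$. If either statement fails, we will find $w$ with $D_\alpha(w)<R$ and $D_\beta(w)<R$, contrary to the definition of $R$.

(1) Suppose that $D_\alpha(m)<R-Q$; the other case is symmetric. Choose $p$ with $D_\beta(p)\leq r$, and let $w\in[m,p]$ be at distance $\min\{Q/2,d(m,p)\}$ from $m$. Then $D_\alpha(w)<R$. If $w=p$, then $D_\beta(w)\leq r<R$. Otherwise, Lemma \ref{convex} gives $D_\beta(w)\leq\max\{R+1-Q,r\}+E<R$.

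(2) Suppose that $(y|z)_m>Q$. Let $w\in[m,y]$ and $w'\in[m,z]$ be at distance $Q/2$ from $m$. Each is at distance at least $Q/2$ from both ends of its geodesic. By Lemma \ref{convex}, both $D_\alpha(w)$ and $D_\beta(w')$ are at most $R+1-Q+E<R-2\delta$. Since $d(w,w')\leq\delta$, we also have $D_\beta(w)<R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Let $r_1$ be given by Theorem \ref{KW}, and define
$$Q_1=Q(r_1),\quad r_2=2Q_1+2\delta,\quad Q_2=Q(r_2),\quad r_3=2Q_2+2\delta,\quad L=4\big(Q_2+\rho(r_3)\big).$$
Suppose that $\|[f,g]\|>L$. A Nielsen move replaces $[f,g]$ by a conjugate of $[f,g]^{\pm1}$, and it does not affect whether the pair is a free basis. By Theorem \ref{KW}, we may therefore assume that $f$ is $r_1$--short.

\medskip
\noindent\emph{Case 1: $f^ng$ is $r_2$--short for some $n\in\Z$.} Replace $g$ by $f^ng$. We apply Lemma \ref{balanced} with $\alpha=f$, $\beta=g$ and $r=r_2$. This is allowed, since
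$$R\geq\tfrac14\|[f,g]\|>Q_2+\rho(r_3).$$
The resulting point $m$ satisfies $D_f(m),D_g(m)>\rho(r_3)$. By the bounded roots condition, every nonzero power of $f$ or $g$ moves $m$ by more than $r_3$. Moreover, $D_f(f^im)=D_f(m)$ and $D_g(g^jm)=D_g(m)$, so $(f^im|g^jm)_m\leq Q_2$ for all $i,j$.

Let $s_1\cdots s_l$ be a nonempty alternating product of nonzero powers of $f$ and $g$. The points $x_i=s_1\cdots s_im$ satisfy the hypotheses of Lemma \ref{chain} with $Q=Q_2$. Hence the product is nontrivial.

\medskip
\noindent\emph{Case 2: no element $f^ng$ is $r_2$--short.} We apply Lemma \ref{balanced} with $\alpha=f$, $\beta=gfg^{-1}$ and $r=r_1$. This is allowed, since $[f,g]=\alpha\beta^{-1}$ and so
$$R\geq\tfrac12\|[f,g]\|>Q_1+\rho(r_2).$$
For the resulting point $m$, both $D_f(m)$ and $D_f(g^{-1}m)=D_\beta(m)$ lie in $(\rho(r_2),R+1]$. Let $P$ be the family consisting of the points $f^nm$ and $f^ng^{-1}m$, for $n\in\Z$. It has two properties.
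\begin{itemize}
\item[(a)] Different members of $P$ are more than $r_2$ apart. For two members of the same kind, this follows from the bounded roots condition. For the remaining pairs, $d(f^im,f^jg^{-1}m)=D_{gf^{i-j}}(m)>r_2$, because $gf^{i-j}$ is conjugate to $f^{i-j}g$.
\item[(b)] If $y\in P$ and $z\in gP$, then $(y|z)_m\leq Q_1$. Indeed, $D_\alpha\leq R+1$ on $P$ and $D_\beta\leq R+1$ on $gP$.
\end{itemize}

Let $F$ be the abstract free group on the letters $f,g$, acting on $X$ through $G$. Let $\mathcal T$ be the Bass--Serre tree of $F$ as an HNN extension of $\langle f\rangle$ over the trivial group. Its vertices are the cosets $w\langle f\rangle$, and for each $w\in F$ it has an edge $e_w$ joining $w\langle f\rangle$ to $wg\langle f\rangle$. Assign the point $wm$ to the edge $e_w$. This assignment is equivariant. The edges at the vertex $\langle f\rangle$ correspond exactly to the members of $P$, and those at $g\langle f\rangle$ to the members of $gP$.

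Given $w\neq1$ in $F$, take the reduced edge path whose first edge is $e_1$ and whose last edge is $e_w$. Let $x_0=m,\dots,x_l=wm$ be the assigned points. Consecutive edges share a vertex, so (a) gives $d(x_{i-1},x_i)>r_2$. Given three consecutive edges, translate the middle one to $e_1$. One of the other two is then incident to $\langle f\rangle$, and the other to $g\langle f\rangle$. So (b) gives $(x_{i-1}|x_{i+1})_{x_i}\leq Q_1$. By Lemma \ref{chain}, $wm\neq m$. Hence $F\to G$ is injective.
\end{proof}

We now turn to verifying the bounded roots condition. It is automatic when the power has definite stable length.

\begin{lemma}\label{lox}
Let $h$ be an isometry of $X$ and $n\geq1$. If $\|h^n\|\geq c>0$ and $d(x,h^nx)\leq\varepsilon$, then $d(x,hx)$ is bounded in terms of $\delta$, $c$ and $\varepsilon$ only.
\end{lemma}
\begin{proof}
Let $u=h^n$. Since $\|h\|\leq\|u\|\leq\varepsilon$, the isometry $h$ is $r$--short for $r=\varepsilon+c_\delta$. We have
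$$c|i-j|\leq d(u^ix,u^jx)\leq\varepsilon|i-j|.$$
Hence every geodesic $[x,u^jx]$ lies within some $B=B(\delta,c,\varepsilon)$ of the orbit $\langle u\rangle x$. The function $D_h$ is constant on this orbit. For large $j$, Lemma \ref{convex} shows that the midpoint $w$ of $[x,u^jx]$ satisfies $D_h(w)\leq3r+6\delta$. Therefore $D_h(x)\leq3r+6\delta+2B$.
\end{proof}

\begin{lemma}\label{curvegraph}
For every subsurface $Y$, the stabilizer of $Y$ in $\Mod(S)[3]$ acts on $C(Y)$ with bounded roots, for a function $\rho_0$ which depends only on $S$.
\end{lemma}
\begin{proof}
Let $h$ be in the stabilizer, let $p\in C(Y)$ be a vertex, and suppose that $d_Y(p,h^np)\leq\varepsilon$ with $n\geq1$.

First let $Y$ be an annulus, and put $t=|p\cdot hp|$. If $t=0$, then $d_Y(p,hp)\leq1$. Otherwise \eqref{annulus} gives $|p\cdot h^np|\geq nt-(n-1)\geq t$, so $d_Y(p,hp)\leq\varepsilon$.

Now let $Y$ be non--annular. The curves of $\partial Y$ are fixed by $h$, so they neither cross $\sigma(h)$ nor cut a pseudo--Anosov component. If no curve of $\sigma(h)$ is a vertex of $C(Y)$, then $h$ is the identity on $Y$ or $Y$ is a pseudo--Anosov component. The first case is trivial, and the second follows from Lemmas \ref{rate} and \ref{lox}.

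Otherwise, let $c\in\sigma(h)$ be a vertex of $C(Y)$. There is an active domain $Z\subsetneq Y$ which has $c$ as a boundary curve or as its core. Every vertex of $C(Y)$ with empty projection to $Z$ is within distance $1$ of $c$. Put $j=\lfloor M/k(S)\rfloor+1$. If $\pi_Z(p)\neq\emptyset$, then Lemma \ref{rate} gives
$$d_Z(p,h^{nj}p)\geq k(S)\,nj>M.$$
By Theorem \ref{BGIT}, a geodesic from $p$ to $h^{nj}p$ contains a vertex with empty projection to $Z$. This geodesic has length at most $j\varepsilon$. So $d_Y(p,c)\leq j\varepsilon+1$, and this also holds if $\pi_Z(p)=\emptyset$. Since $h(c)=c$, we conclude that $d_Y(p,hp)\leq2j\varepsilon+2$.
\end{proof}

\begin{remark}
Taking $Y=S$, we already see that $f,g\in\Mod(S)[3]$ generate a free group whenever $[f,g]$ has large stable length on $C(S)$. This leaves infinitely many conjugacy classes of commutators untreated. To reduce them to finitely many, we must use all subsurfaces.
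\end{remark}

\subsection{The main theorem}\label{maintheorem}
Fix an admissible subgroup $G$ and a $G$--orbit $\Y$ of subsurfaces. We use the notation of Theorem \ref{QT}.

The following lemma is the induction of \cite[Propositions 3.1 and 3.6]{Wat}, carried out with the projections $\hp$; see also \cite[Lemma 2.4]{BBFS}.

\begin{lemma}\label{propagate}
Let $v\in G$ and $Y\in\Y$ satisfy $vY\neq Y$ and $\hd_{vY}(Y,v^2Y)>K$. Then $\|v\|_{X(\Y)}\geq K/A$.
\end{lemma}
\begin{proof}
Put $Y_i=v^iY$, so that $\hd_{Y_j}(Y_{j-1},Y_{j+1})>K$ for all $j$. We claim that, for $i<j$,
$$Y_i\neq Y_j\qquad\text{and}\qquad\hp_{Y_j}(Y_i)=\hp_{Y_j}(Y_{j-1}).$$
This is clear for $j=i+1$. If it holds for $j$, then $\hd_{Y_j}(Y_i,Y_{j+1})>K>\theta$, and Theorem \ref{QT}(1) and (2) give the claim for $j+1$. In the same way, $\hp_{Y_j}(Y_l)=\hp_{Y_j}(Y_{j+1})$ for $l>j$.

Thus the distinct subsurfaces $Y_1,\dots,Y_{l-1}$ all satisfy $\hd_{Y_j}(Y_0,Y_l)>K$. For a vertex $x\in C(Y)$, Theorem \ref{QT}(5) gives $d(x,v^lx)\geq(l-1)K/A$.
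\end{proof}

\begin{proposition}\label{roots}
The action of $G$ on $X(\Y)$ has bounded roots.
\end{proposition}
\begin{proof}
Let $h\in G$ and $u=h^n$ with $n\geq1$. Let $x\in C(V)$ be a vertex with $d(x,ux)\leq\varepsilon$. Put
$$z=hx,\qquad W=hV,\qquad I=I(V,W).$$
We must bound $d(x,z)$ independently of $h$, $n$ and $x$.

Since $u$ commutes with $h$, we also have $d(z,uz)\leq\varepsilon$. Let $\varepsilon'=\max\{K,A\varepsilon\}$. By Theorem \ref{QT}(5),
\begin{equation}\label{small}
\hd_Y(x,ux)\leq\varepsilon'\quad\text{and}\quad\hd_Y(z,uz)\leq\varepsilon'\qquad\text{for all }Y\in\Y,
\end{equation}
and each of $I(V,uV)$ and $I(W,uW)$ has at most $A\varepsilon/K+2$ elements. By two applications of Theorem \ref{QT}(4), all but at most four elements of $uI=I(uV,uW)$ lie in $I(uV,V)\cup I\cup I(W,uW)$. Hence
\begin{equation}\label{almost}
|uI\setminus I|\leq J:=2A\varepsilon/K+8.
\end{equation}

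Call $Y\in\Y$ \emph{moving} if $hY\neq Y$. If $Y$ is moving, then no nonzero power of $h$ fixes it, so the subsurfaces $u^jY$ are pairwise distinct.

\medskip
\noindent\emph{Case 1: there is a moving $Y$ with $Y,uY,\dots,u^4Y\in I$.} For distinct $Y_0,Y_1,Y_2\in I$, the element $Y_1$ lies between the other two if and only if $\hd_{Y_1}(Y_0,Y_2)>K$. One direction is Theorem \ref{QT}(3). For the other, suppose that $Y_0$, say, is the middle element. Then Theorem \ref{QT}(3) and (2) give $\hp_{Y_1}(Y_2)=\hp_{Y_1}(Y_0)$, so $\hd_{Y_1}(Y_0,Y_2)\leq\theta$.

It follows that the injection $u:I\cap u^{-1}I\to I$ preserves betweenness, so it is increasing or decreasing. Applying it twice, we see that the pairs $(Y,u^2Y)$ and $(u^2Y,u^4Y)$ are ordered in the same way. Thus $u^2Y$ lies between $Y$ and $u^4Y$, and
$$\hd_{u^2Y}(Y,u^4Y)>K.$$
Lemma \ref{propagate} with $v=u^2$ gives $\|u\|\geq K/(2A)$. Now Lemma \ref{lox} bounds $d(x,z)$.

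\medskip
\noindent\emph{Case 2: there is no such $Y$.} By Theorem \ref{QT}(5), it is enough to bound $\Sigma(x,z)$. Only elements of $I$ contribute to this sum.

For each moving $Y\in I$, there is a least $j\in\{1,2,3,4\}$ with $u^jY\notin I$, and then $u^jY\in uI\setminus I$. By \eqref{almost}, $I$ has at most $4J$ moving elements. By \eqref{small}, every $U\in\Y$ satisfies
$$\hd_U(x,z)=\hd_{uU}(ux,uz)\leq\hd_{uU}(x,z)+2\varepsilon'.$$
Since $u^jY\notin I$, we have $\hd_{u^jY}(x,z)\leq K$, and so $\hd_Y(x,z)\leq K+8\varepsilon'$. The moving elements therefore contribute at most $4J(K+8\varepsilon')$.

Next we show that $h$ fixes at most one element of $I$. If $hV=V$, then $I=\{V\}$. Otherwise $V$ and $W$ are moving, and two fixed elements would be ordered as $V<Y<Y'<W$. By Theorem \ref{QT}(3) and (2), $\hp_Y(W)=\hp_Y(Y')$. Applying $h^{-1}$ gives $\hp_Y(V)=\hp_Y(Y')$. Hence $\hd_Y(V,W)\leq\theta$, which contradicts $Y\in I\setminus\{V,W\}$.

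Finally, suppose that $Y\in I$ is fixed by $h$, and choose $p\in\hp_Y(x)$. Then $up\in\hp_Y(ux)$ and $hp\in\hp_Y(z)$. By \eqref{small}, $d_Y(p,up)\leq\varepsilon'$, so Lemma \ref{curvegraph} gives $d_Y(p,hp)\leq\rho_0(\varepsilon')$. Hence $\hd_Y(x,z)\leq\rho_0(\varepsilon')+2\theta$. Altogether,
\[
\Sigma(x,z)\leq4J(K+8\varepsilon')+\rho_0(\varepsilon')+2\theta.\qedhere
\]
\end{proof}

Since $G$ has finite index, there are finitely many $G$--orbits of subsurfaces. We denote them by $\Y_1,\dots,\Y_s$, and we put $X_i=X(\Y_i)$.

\begin{lemma}\label{finite}
For every $L$, the elements $h\in G$ such that $\|h\|_{X_i}\leq L$ for all $i$ lie in finitely many conjugacy classes of $\Mod(S)$.
\end{lemma}
\begin{proof}
We first bound the stable word length $\tau(h)=\lim_j|h^j|/j$, following the proof of the embedding theorem of \cite{BBF}. Choose $V_i\in\Y_i$ and a vertex $x_i\in C(V_i)$. There is a constant $C$ such that
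$$\diam\big(\pi_Y(\mu)\cup\hp_Y(x_i)\big)\leq C\qquad\text{for all }i\text{ and all }Y\in\Y_i.$$
Indeed, for $Y\neq V_i$ this follows from Theorem \ref{QT}(1), because $d_Y(\mu,\partial V_i)$ is bounded in terms of the intersection number of $\mu$ and $\partial V_i$. Only finitely many $Y$ remain.

By equivariance, $d_Y(\mu,h\mu)\leq\hd_Y(x_i,hx_i)+2C$ for all $h\in G$ and $Y\in\Y_i$. Take the threshold $T$ in Theorem \ref{DF} larger than $K+4C$ for the constant $K$ of every $\Y_i$. If $d_Y(\mu,h\mu)\geq T$, then $\hd_Y(x_i,hx_i)>K$ and $d_Y(\mu,h\mu)\leq2\hd_Y(x_i,hx_i)$. By Theorems \ref{DF} and \ref{QT}(5), there is a constant $A'$ with
$$|h|\leq A'\sum_{i=1}^s d(x_i,hx_i)+A'\qquad\text{for all }h\in G.$$
Applying this to powers, we see that every $h$ as in the statement satisfies $\tau(h)\leq L':=A'sL$.

It remains to show that $\mathcal E=\{h\in\Mod(S)[3]\mid\tau(h)\leq L'\}$ consists of finitely many conjugacy classes. There are finitely many orbits of multicurves, so we may fix a multicurve $\sigma$, possibly empty, and consider only those $h\in\mathcal E$ with $\sigma(h)=\sigma$.

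Let $H_\sigma$ be the group of mapping classes which fix each puncture of $S$ and each oriented curve of $\sigma$. It contains all such $h$. Cutting along $\sigma$ gives a surjection from $H_\sigma$ to the product, over the components of $S\setminus\sigma$, of the groups of mapping classes fixing every puncture. The kernel is the group of multitwists along $\sigma$, and it is central \cite[Proposition 3.20]{FM}.

Fix a hyperbolic metric on $S$. There is $B>1$ such that any mapping class $\phi$ multiplies the length of each curve by at most $B^{|\phi|}$. If $Z$ is a pseudo--Anosov component of $h$ with stretch factor $\lambda$, and $c\in C(Z)$, then the length of $h^j(c)$ has exponential growth rate $\lambda$. Hence $\lambda\leq B^{L'}$.

By a theorem of Arnoux--Yoccoz and Ivanov \cite[Theorem 14.9]{FM}, a fixed surface has finitely many conjugacy classes of pseudo--Anosov classes with bounded stretch factor. This remains true for conjugacy in a finite index subgroup. So the images of our elements $h$ lie in finitely many conjugacy classes of the product.

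Choose one of our elements $h_0$ over each of these classes. Any other element over the same class is conjugate to $h_0t$, for a multitwist $t=\prod_{c\in\sigma}t_c^{n_c}$. Since $t$ commutes with $h_0$, we have $\tau(t)\leq\tau(h_0t)+\tau(h_0)\leq2L'$. The stable length of $t$ on the curve graph of the annulus around $c$ is $|n_c|$, so Theorem \ref{DF} bounds every $|n_c|$. Thus there are finitely many choices of $t$.
\end{proof}

We can now combine Propositions \ref{criterion} and \ref{roots} with Lemma \ref{finite}.

\begin{proof}[Proof of Theorem \ref{main}]
(1) By Proposition \ref{roots}, Proposition \ref{criterion} applies to the action of $G$ on each $X_i$. Let $L$ be the largest of the resulting constants, and let $\mathcal F$ be the union of the conjugacy classes given by Lemma \ref{finite}. If $f,g\in G$ and $[f,g]\notin\mathcal F$, then $\|[f,g]\|_{X_i}>L$ for some $i$. Hence $f$ and $g$ freely generate a free group.

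(2) The group $\Mod(S)$ is residually finite (\cite{Gro}, \cite[Theorem 6.11]{FM}). So it has a finite index normal subgroup $\Gamma\leq G$ which omits a representative of each nontrivial conjugacy class in $\mathcal F$. By normality, $\Gamma\cap\mathcal F\subseteq\{1\}$. If $f\in G$ and $g\in\Gamma$, then $[f,g]\in\Gamma$. Therefore either $[f,g]=1$ or part (1) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{power}]
Let $N=[\Mod(S):\Gamma]$. Since $\Gamma$ is normal, it contains $f^p$ and $g^q$.
\end{proof}

For the second corollary, we need an admissible subgroup which contains the Johnson kernel. The argument is a mod $3$ version of the standard computation of the Johnson homomorphism on a bounding pair \cite[\S6.6]{FM}.

\begin{lemma}\label{kernel}
Let $S$ be closed, and let $\bar\pi$ be the largest quotient of $\pi/\gamma_3\pi$ of exponent $3$. The kernel $G_0$ of $\Mod(S)\to\Out(\bar\pi)$ is admissible and contains $\mathcal I_2(S)$.
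\end{lemma}
\begin{proof}
Let $q$ be the genus and $H=H_1(S;\Z/3)$. For a symplectic basis $a_1,b_1,\dots,a_q,b_q$ of $H$, put $\omega_l=\sum_{i\leq l}a_i\wedge b_i$. The group $\bar\pi$ is finite, its abelianization is $H$, and its commutator subgroup is the central subgroup $\Lambda^2H/\langle\omega_q\rangle$. So $G_0$ has finite index, and $\mathcal I_2(S)\leq G_0\leq\Mod(S)[3]$. Suppose that $h\in G_0$ sends a curve $c$ to a disjoint curve $c'\neq c$.

If $c$ separates, let $S_1$ and $S_2$ be its sides, with $c'\subseteq S_2$. One side of $c'$ has homology strictly containing $H_1(S_1;\Z/3)$. The other side has homology contained in $H_1(S_2;\Z/3)$. Neither can be $h(S_1)$, since $h$ acts trivially on $H$. This is a contradiction.

If $c$ does not separate, orient it and give $c'$ the image orientation. Then $[c']=[c]$ in $H$. So $c$ and $c'$ are homologous over $\Z$, and they cobound a subsurface of genus $l$ with $1\leq l\leq q-2$. For a suitable basis with $a_q=[c]$, the conjugacy classes of $c$ and $c'$ in $\bar\pi$ have representatives which differ by the central element $\pm\omega_l$.

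These classes are equal, since $h\in G_0$. Conjugation changes a representative of $c$ only by an element of $a_q\wedge H$. Hence $\omega_l\in a_q\wedge H+\langle\omega_q\rangle$. Setting $a_q=b_q=0$, we find that $\omega_l$ is a multiple of $\omega_{q-1}$. This is false for $1\leq l\leq q-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{johnson}]
Part (1) follows from Theorem \ref{main}(1) with $G=G_0$. The groups $\mathcal I_k(S)$ are normal in $\Mod(S)$, they decrease with $k$, and their intersection is trivial \cite{BL}. So, for large $k$, the group $\mathcal I_k(S)$ contains none of the finitely many nontrivial conjugacy classes in part (1). This proves part (2).
\end{proof}

\end{document}
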